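\documentclass[12pt]{article}
\usepackage[top=2cm,bottom=3cm,left=2cm,right=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Joint concavity of the Ising magnetization\\ and monotonicity of the inverse covariance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Ising ferromagnet on a finite set $V$, with Hamiltonian
\[
H(\sigma)=-\sum_{\{x,y\}}J_{xy}\sigma_x\sigma_y-\sum_x h_x\sigma_x,\qquad J_{xy}\ge0,\quad h_x\ge0 .
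\]
Griffiths, Hurst and Sherman (1970) showed that the Hessian in $h$ of the magnetization at any site has nonpositive entries. We prove that this Hessian is negative semidefinite, so that the magnetization is a concave function of the field vector on the whole orthant $[0,\infty)^V$. We deduce that if $\chi$ is the covariance matrix of the spins, then $\chi^{-1}+J$ is nondecreasing, as a quadratic form, in every coupling and every field. This extends the inequality of Lebowitz (1974) to test functions of arbitrary sign. As a consequence, the problem of distributing a budget of field so as to maximize the magnetization, which Lynn and Lee (2016) treated in the mean-field approximation, is a concave program for the exact model in a nonnegative field, at every temperature. We also show that the infrared bound of Fr\"ohlich, Simon and Spencer (1976) survives an arbitrary nonnegative field, and that up to the additive constant $2\log2-1$ it holds for all transitive couplings, without reflection positivity. The main theorem extends to spin-$S$ and $\varphi^4$ models.
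\end{abstract}

\section{Introduction}

Much of what is known about ferromagnets outside perturbative regimes rests on a short list of correlation inequalities. Let $V$ be a finite set, let $J=(J_{xy})_{x,y\in V}$ be a symmetric matrix with nonnegative entries and zero diagonal, and let $h\in[0,\infty)^V$. The \emph{Ising ferromagnet} with couplings $J$ and field $h$ is the probability measure
\begin{equation}\label{ising}
\mu_{J,h}(\sigma):=\frac1{Z_{J,h}}\exp\Bigl\{\sum_{\{x,y\}}J_{xy}\sigma_x\sigma_y+\sum_xh_x\sigma_x\Bigr\},\qquad \sigma\in\{-1,1\}^V,
\end{equation}
where the first sum runs over unordered pairs and the inverse temperature is absorbed in $J$ and $h$. Denote expectations by $\la\cdot\ra$. The magnetizations and the covariance matrix are
\[
m_x:=\la\sigma_x\ra,\qquad \chi_{xy}:=\la\sigma_x\sigma_y\ra-m_xm_y .
\]
Griffiths \cite{Gr67} proved that $m_x\ge0$ and $\chi_{xy}\ge0$. Griffiths, Hurst and Sherman \cite{GHS} proved that
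\begin{equation}\label{ghs}
\frac{\partial^2m_z}{\partial h_x\,\partial h_y}=\frac{\partial\chi_{xy}}{\partial h_z}\le0\qquad\text{for all }x,y,z\in V,
\end{equation}
and Lebowitz \cite{Leb} proved that when $h=0$ the fourth cumulants satisfy
\begin{equation}\label{leb}
u_4(w,x,y,z)\le0\qquad\text{for all }w,x,y,z\in V .
\end{equation}
Other proofs, and extensions to real valued spins, were given by Ellis and Monroe \cite{EM} and by Ellis, Monroe and Newman \cite{EMN}.

The GHS inequality \eqref{ghs} is known as the concavity of the magnetization, and it does imply that $m_z$ is concave along any segment on which all the fields move in the same direction. It says nothing about a segment on which field is transferred from some sites to others, because a matrix with nonpositive entries may have positive eigenvalues; the function $-h_1h_2$ is an example. So \eqref{ghs} leaves the following question: \emph{is $m_z$ a concave function on $[0,\infty)^V$?} The question arises as soon as one optimizes over fields. Lynn and Lee \cite{LL} posed the problem of distributing a given budget of field so as to maximize the total magnetization, and gave conditions under which the mean-field approximation of the magnetization is concave, so that gradient ascent finds its global maximum. On a set of fields with fixed sum, every direction has coordinates of both signs. The inequality \eqref{leb} has the same limitation. It bounds the variation of the inverse two-point function at zero momentum, as in Glimm and Jaffe \cite{GJ}, but it cannot be tested against a plane wave.

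In this paper we answer the question, for all graphs and all temperatures. For symmetric matrices we write $A\preceq B$ if $B-A$ is positive semidefinite, while $\le$ between vectors or matrices is understood entry by entry. The matrix $\chi=\chi(J,h)$ is positive definite, because $\mu_{J,h}$ charges every configuration.

\begin{Theorem}\label{t1}
For every Ising ferromagnet on a finite set $V$ the following holds.

\noindent{\rm(a)} For each $z\in V$, the function $h\mapsto m_z(J,h)$ is concave on $[0,\infty)^V$.

\noindent{\rm(b)} If $0\le J\le J'$ and $0\le h\le h'$, then
\begin{equation}\label{mono}
\chi(J,h)^{-1}+J\;\preceq\;\chi(J',h')^{-1}+J' .
\end{equation}
In particular $\chi(J,h')\preceq\chi(J,h)$: increasing the field does not increase the variance of any real linear combination of the spins.
\end{Theorem}

Parts (a) and (b) are contained in Propositions \ref{concave} and \ref{inverse}. For a Gaussian field the two sides of \eqref{mono} are equal, so $\chi^{-1}+J$ plays the role of the self-energy. In a translation invariant model, \eqref{mono} says that the self-energy is monotone at every momentum.

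The closest earlier results that we know are inequalities between matrix entries. Aizenman's random current formula \cite{Aiz} gives $|u_4(w,x,y,z)|\le2\la\sigma_w\sigma_y\ra\la\sigma_x\sigma_z\ra$. This implies that the $2\times2$ principal minors of the matrix $-u_4(\cdot,\cdot,y,z)$ are nonnegative; we show in Remark \ref{rleb} that the whole matrix is positive semidefinite. Sokal \cite{Sok} derived pointwise mean-field bounds from correlation inequalities. Ding, Song and Sun \cite{DSS} proved that $\chi_{xy}(J,h)\le\chi_{xy}(J,0)$ for fields $h$ of arbitrary sign. Their inequality was recently extended to real valued spins through maximum principles by Abdelghani, Bauerschmidt, Bodineau and Dagallier \cite{ABBD} and by Ho \cite{Ho}. It has no analogue for quadratic forms, see Remark \ref{signs}. Comparisons of covariance matrices as quadratic forms are available for log-concave measures, by Brascamp and Lieb \cite{BL}, for Gaussian weights on lattices, by Regev and Stephens-Davidowitz \cite{RS}, and for reflection positive models, by Fr\"ohlich, Simon and Spencer \cite{FSS}. A general Ising ferromagnet belongs to none of these classes. We know of no earlier proof of either part of Theorem \ref{t1}, nor of a place where they are recorded as formal conjectures.

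The proof is an induction on the number of sites and on the number of sites with nonzero field. We take this scheme from \cite{DSS}; it is also used in \cite{Ho}. The new point is that the statement about quadratic forms is strong enough to reproduce itself. When the field at a site $x$ is switched on, we may apply the induction hypothesis to a test function that has been modified by a multiple of $\sigma_x$. One choice of the multiple cancels the only term whose sign is unknown.

We prove the concavity of the magnetization in \S\ref{s2}. In \S\ref{s3} we derive from it a four-point inequality and the monotonicity \eqref{mono}. The problem of Lynn and Lee is treated in \S\ref{s4}, and the infrared bounds are obtained in \S\ref{s5}. In \S\ref{s6} we extend Theorem \ref{t1} to other spin distributions.

\section{Concavity of the magnetization}\label{s2}

In this section we prove part (a) of Theorem \ref{t1}. In \S\ref{s21} we compare the third cumulants of two mixtures of the same pair of measures; this step does not involve the Ising model. The induction is carried out in \S\ref{s22}.

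For $f\in\R^V$ let $\sigma_f:=\sum_xf_x\sigma_x$. Given a probability measure $\nu$ on $\{-1,1\}^V$ and functions $F$ and $Y$, write $\nu F$ for the mean of $F$ and
\[
\kappa_\nu(F,F,Y):=\nu\bigl[(F-\nu F)^2\,(Y-\nu Y)\bigr]
\]
for the third joint cumulant. Differentiating \eqref{ising} we get
\begin{equation}\label{hess}
\sum_{x,y}f_xf_y\,\frac{\partial^2m_z}{\partial h_x\partial h_y}
=\frac{\partial}{\partial h_z}\,(f\cdot\chi f)=\kappa_{\mu_{J,h}}(\sigma_f,\sigma_f,\sigma_z).
\end{equation}

\begin{Definition}\rm
A probability measure $\nu$ on $\{-1,1\}^V$ has \emph{property} (C) if
\[
\kappa_\nu(\sigma_f,\sigma_f,\sigma_z)\le0\qquad\text{for all }f\in\R^V\text{ and all }z\in V .
\]
\end{Definition}

\subsection{Mixtures of two measures}\label{s21}

Let $\nu_+$ and $\nu_-$ be probability measures on $\{-1,1\}^V$, and for $0<p<1$ let
\[
\nu_p:=p\,\nu_++(1-p)\,\nu_- .
\]
To a pair of functions $F,Y$ we associate the numbers
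\begin{equation}\label{data}
\begin{aligned}
a&:=\nu_+F-\nu_-F, &\qquad v&:=\Var_{\nu_+}F-\Var_{\nu_-}F, &\qquad t_+&:=\kappa_{\nu_+}(F,F,Y),\\
b&:=\nu_+Y-\nu_-Y, & c&:=\Cov_{\nu_+}(F,Y)-\Cov_{\nu_-}(F,Y), & t_-&:=\kappa_{\nu_-}(F,F,Y),
\end{aligned}
\end{equation}
none of which depends on $p$.

\begin{Lemma}[Third cumulant of a mixture]\label{mix}
We have $\kappa_{\nu_p}(F,F,Y)=(1-p)\,K(p,a)$, where
\begin{equation}\label{K}
K(p,\alpha):=\frac{p}{1-p}\,t_++t_-+p\,b\,v+2p\,\alpha\,c-p\,(2p-1)\,\alpha^2\,b,\qquad\alpha\in\R .
\end{equation}
\end{Lemma}

\begin{proof}
Let $q=1-p$. Then $F-\nu_pF=(F-\nu_+F)+qa=(F-\nu_-F)-pa$, and the same holds for $Y$ with $b$ in place of $a$. Expanding the products,
\begin{align*}
\nu_+\bigl[(F-\nu_pF)^2(Y-\nu_pY)\bigr]&=t_++qb\,\Var_{\nu_+}F+2qa\,\Cov_{\nu_+}(F,Y)+q^3a^2b,\\
\nu_-\bigl[(F-\nu_pF)^2(Y-\nu_pY)\bigr]&=t_--pb\,\Var_{\nu_-}F-2pa\,\Cov_{\nu_-}(F,Y)-p^3a^2b .
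\end{align*}
Add these identities with weights $p$ and $q$. Since $pq^3-qp^3=-pq\,(2p-1)$, the result is
\[
p\,t_++q\,t_-+pq\,(bv+2ac)-pq\,(2p-1)\,a^2b=q\,K(p,a).\qedhere
\]
\end{proof}

\begin{Lemma}[Comparison of mixtures]\label{compare}
Let $x\in V$. Suppose that $\nu_+$ is supported on $\{\sigma_x=1\}$, that $\nu_-$ is supported on $\{\sigma_x=-1\}$, and that $\nu_+\sigma_z\ge\nu_-\sigma_z$ for all $z\in V$. Let $0<r\le p<1$. If $\nu_r$ and $\nu_+$ have property {\rm(C)}, then so does $\nu_p$.
\end{Lemma}

\begin{proof}
Fix $f\in\R^V$ and $z\in V$, and use the notation \eqref{data} and \eqref{K} with $F=\sigma_f$ and $Y=\sigma_z$. For $\alpha\in\R$ let
\[
F_\alpha:=F+\frac{\alpha-a}{2}\,\sigma_x ,
\]
which is again a linear combination of the spins. The spin $\sigma_x$ is constant under each of $\nu_+$ and $\nu_-$. Hence replacing $F$ by $F_\alpha$ turns $a$ into $\alpha$ and leaves $b$, $v$, $c$ and $t_\pm$ unchanged. By Lemma \ref{mix} and property (C) of $\nu_r$,
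\begin{equation}\label{hyp}
K(r,\alpha)\le0\qquad\text{for all }\alpha\in\R .
\end{equation}

We first use \eqref{hyp} in the case $z=x$. Then $t_+=t_-=c=0$ and $b=2$, so that $K(r,0)=2rv$. Therefore $v\le0$. Notice that $v$ depends on $f$ but not on $z$.

Now let $z$ be arbitrary and choose $\alpha=pa/r$. With this choice the terms containing $c$ in $K(p,a)$ and in $K(r,\alpha)$ are equal, and
\begin{equation}\label{key}
K(p,a)-K\Bigl(r,\frac{pa}{r}\Bigr)
=\Bigl(\frac p{1-p}-\frac r{1-r}\Bigr)\,t_+\;+\;(p-r)\,b\,v\;-\;\Bigl(\frac1r-\frac1p\Bigr)\,p^2a^2\,b .
\end{equation}
We have $t_+\le0$ by property (C) of $\nu_+$, $b\ge0$ by assumption, and $v\le0$. Since $r\le p$, the three terms on the right of \eqref{key} are nonpositive. Together with \eqref{hyp} this gives $K(p,a)\le0$, that is, $\kappa_{\nu_p}(\sigma_f,\sigma_f,\sigma_z)\le0$.
\end{proof}

\subsection{The induction}\label{s22}

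\begin{Proposition}[Concavity]\label{concave}
For all $J\ge0$ and $h\ge0$ the measure $\mu_{J,h}$ has property {\rm(C)}. Consequently each $m_z$ is a concave function of $h\in[0,\infty)^V$, and
\begin{equation}\label{hmono}
\chi(J,h')\preceq\chi(J,h)\qquad\text{whenever }0\le h\le h' .
\end{equation}
\end{Proposition}

\begin{proof}
We argue by induction on $|V|$ and, for a given $V$, on the number of sites $x$ with $h_x>0$. There is nothing to prove if $V$ is empty. If $h=0$ the measure is invariant under $\sigma\mapsto-\sigma$, and all third cumulants of linear functions vanish.

Otherwise choose $x$ with $h_x>0$, and let $h^0$ be obtained from $h$ by setting the coordinate at $x$ to zero. The conditional measures $\nu_\pm:=\mu_{J,h}(\,\cdot\,|\,\sigma_x=\pm1)$ do not depend on $h_x$. Hence
\[
\mu_{J,h}=\nu_p,\qquad\mu_{J,h^0}=\nu_r,\qquad\text{with}\quad\frac p{1-p}=e^{2h_x}\,\frac r{1-r},
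\]
and $0<r<p<1$. We check the hypotheses of Lemma \ref{compare}. The measure $\nu_r$ has property (C) because $h^0$ has fewer nonzero coordinates than $h$. Under $\nu_+$ the spin $\sigma_x$ is constant, and the other spins form an Ising ferromagnet on $V\setminus\{x\}$ with fields $h_y+J_{xy}\ge0$. Third cumulants are unchanged when a constant is added to an argument, and they vanish when an argument is constant, so $\nu_+$ has property (C) by the induction on $|V|$. Finally,
\[
2p\,(1-p)\,(\nu_+\sigma_z-\nu_-\sigma_z)=\chi_{xz}(J,h)\ge0
\]
by Griffiths' inequality. The lemma shows that $\mu_{J,h}$ has property (C).

By \eqref{hess}, the Hessian of $m_z$, which equals $\partial\chi/\partial h_z$, is negative semidefinite at every point of the convex set $[0,\infty)^V$. This gives the concavity of $m_z$. Integrating along the segment from $h$ to $h'$ gives \eqref{hmono}.
\end{proof}

\begin{Remark}\rm\label{signs}
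The sign condition on the field cannot be dropped. Take two spins with coupling $J$ and $f=(1,-1)$. As $J\to\infty$ the variance of $\sigma_1-\sigma_2$ tends to $0$ when $h=0$, and it tends to $8/9$ when $h=(J,-J)$. So the inequality $\chi(J,h)\le\chi(J,0)$ of \cite{DSS}, valid for all real $h$, becomes false if $\le$ is replaced by $\preceq$.
\end{Remark}

\section{The inverse covariance matrix}\label{s3}

We now vary the couplings. In \S\ref{s31} we treat the model without field, by letting one of its spins act as a field on the others. In \S\ref{s32} we return to general $h$ by the converse device, Griffiths' ghost spin \cite{Gr67}.

\subsection{A four-point inequality}\label{s31}

In this subsection $h=0$, and we write $G_{xy}:=\la\sigma_x\sigma_y\ra$, so that $G=\chi(J,0)$. For $x\ne y$, the derivative $\partial/\partial J_{xy}$ refers to the common value of $J_{xy}$ and $J_{yx}$.

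\begin{Proposition}[Four-point inequality]\label{four}
Let $x\ne y$ and $\rho:=G_{xy}\in[0,1)$. For $f\in\R^V$ and $u:=Gf$,
\begin{equation}\label{fourp}
\Cov\bigl(\sigma_f^2,\,\sigma_x\sigma_y\bigr)\;\le\;\frac{2\,(u_x-\rho u_y)(u_y-\rho u_x)}{1-\rho^2}\;\le\;2u_xu_y-\rho\,(u_x^2+u_y^2).
\end{equation}
\end{Proposition}

\begin{proof}
Consider the symmetric bilinear form $Q(f,g):=\Cov(\sigma_f\sigma_g,\sigma_x\sigma_y)$, and notice that $u_z=\la\sigma_f\sigma_z\ra$.

Suppose first that $u_x=u_y=0$. Let $\nu:=\mu_{J,0}(\,\cdot\,|\,\sigma_y=1)$. This is a ferromagnet on $V\setminus\{y\}$ with fields $J_{yz}\ge0$, so it has property (C). By spin-flip symmetry $\nu$ and $\mu_{J,0}$ give the same mean to every even function. Thus $\nu\sigma_f=\la\sigma_f\sigma_y\ra=0$, and
\begin{equation}\label{q0}
Q(f,f)=\nu(\sigma_f^2\sigma_x)-\nu(\sigma_f^2)\,\nu\sigma_x=\kappa_\nu(\sigma_f,\sigma_f,\sigma_x)\le0 .
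\end{equation}
Moreover, denoting by $\delta_x$ and $\delta_y$ the coordinate vectors and using $\sigma_x^2=\sigma_y^2=1$,
\begin{equation}\label{q1}
Q(f,\delta_x)=u_y-\rho u_x=0,\qquad Q(f,\delta_y)=u_x-\rho u_y=0 .
\end{equation}

For general $f$ write $f=f_0+s\,\delta_x+t\,\delta_y$, with
\[
s:=\frac{u_x-\rho u_y}{1-\rho^2},\qquad t:=\frac{u_y-\rho u_x}{1-\rho^2}.
\]
Then $s+\rho t=u_x$ and $\rho s+t=u_y$, so $Gf_0$ vanishes at $x$ and $y$, and \eqref{q0} and \eqref{q1} apply to $f_0$. Since $Q(\delta_x,\delta_x)=Q(\delta_y,\delta_y)=0$ and $Q(\delta_x,\delta_y)=1-\rho^2$, we get
\[
Q(f,f)=Q(f_0,f_0)+2st\,(1-\rho^2)\le2st\,(1-\rho^2),
\]
which is the first inequality in \eqref{fourp}. For the second one, compute
\[
2u_xu_y-\rho\,(u_x^2+u_y^2)-2st\,(1-\rho^2)=\rho\,\frac{(u_x-\rho u_y)^2+(u_y-\rho u_x)^2}{1-\rho^2}\ge0.\qedhere
\]
\end{proof}

\begin{Remark}\rm\label{rleb}
The fourth cumulant of $(\sigma_f,\sigma_f,\sigma_x,\sigma_y)$ equals $\Cov(\sigma_f^2,\sigma_x\sigma_y)-2u_xu_y$. It is nonpositive, by \eqref{fourp} if $x\ne y$ and trivially if $x=y$. Hence
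\begin{equation}\label{lebf}
\sum_{w,z}f_wf_z\,u_4(w,z,x,y)\le0\qquad\text{for all }f\in\R^V\text{ and }x,y\in V,
\end{equation}
whereas \eqref{leb} gives this for $f\ge0$. One cannot allow signs in all four arguments: for two strongly coupled spins, $\sigma_1-\sigma_2$ has a positive fourth cumulant.

The first inequality in \eqref{fourp} is an equality for every $f$ when $\{x,y\}$ is a bridge of the graph of nonzero couplings. In that case $\sigma_{f_0}=\sigma_x(X+\tau Y)$, where $\tau=\sigma_x\sigma_y$ and $X,Y,\tau$ are independent. The conditions on $f_0$ force $\la X\ra=\la Y\ra=0$, and so $Q(f_0,f_0)=0$.
\end{Remark}

\subsection{Monotonicity}\label{s32}

\begin{Proposition}[Monotonicity of the inverse covariance]\label{inverse}
If $h=0$, then for $x\ne y$ and $u\in\R^V$,
\begin{equation}\label{dinv}
\frac{\partial}{\partial J_{xy}}\,\bigl(u\cdot G^{-1}u\bigr)\;\ge\;-2u_xu_y+G_{xy}\,(u_x^2+u_y^2).
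\end{equation}
The inequality \eqref{mono} holds whenever $0\le J\le J'$ and $0\le h\le h'$. Furthermore, for all $h\ge0$, $f\in\R^V$ and $x,y\in V$,
\begin{equation}\label{infield}
\kappa_{\mu_{J,h}}(\sigma_f,\sigma_f,\sigma_x\sigma_y)\le2\,(\chi f)_x\,(\chi f)_y .
\end{equation}
\end{Proposition}

\begin{proof}
Write $\partial$ for $\partial/\partial J_{xy}$. We have $f\cdot(\partial G)f=\Cov(\sigma_f^2,\sigma_x\sigma_y)$ and $\partial(G^{-1})=-G^{-1}(\partial G)G^{-1}$. So \eqref{dinv} is \eqref{fourp} with $f=G^{-1}u$. Since $u\cdot(\partial J)u=2u_xu_y$, it follows that $\partial(G^{-1}+J)\succeq0$. Integrating along the segment from $J$ to $J'$ proves \eqref{mono} when $h=h'=0$.

For general $h$, add a site $o$ to $V$ and define couplings $J^*$ on $\{o\}\cup V$ by $J^*_{ox}=h_x$ and $J^*_{xy}=J_{xy}$ for $x,y\in V$. The measure $\mu_{J^*,0}$ conditioned on $\sigma_o=1$ is $\mu_{J,h}$, so its two-point matrix is
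\[
G^*=\begin{pmatrix}1&m^{\mathsf T}\\ m&\chi+m\,m^{\mathsf T}\end{pmatrix}.
\]
By the Schur complement formula, the $V\times V$ block of $(G^*)^{-1}$ is $\chi^{-1}$. Hence $\chi^{-1}+J$ is a principal submatrix of $(G^*)^{-1}+J^*$. Increasing $J$ and $h$ increases $J^*$, and the order $\preceq$ passes to principal submatrices. This proves \eqref{mono}.

By \eqref{mono} we have $\partial(\chi^{-1})+\partial J\succeq0$. Multiplying by $\chi$ on both sides gives $\partial\chi\preceq\chi\,(\partial J)\,\chi$, which is \eqref{infield} for $x\ne y$. If $x=y$ the left hand side of \eqref{infield} is zero and the right hand side is nonnegative.
\end{proof}

\section{Optimal external fields}\label{s4}

In this section we consider the problem of Lynn and Lee \cite{LL} for the exact model with a nonnegative background field. Fix couplings $J\ge0$, a field $h\ge0$, a probability vector $w\in[0,1]^V$ and a budget $B>0$. The task is to maximize
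\[
M(g):=\sum_zw_z\,m_z(J,h+g)\qquad\text{over}\qquad S:=\Bigl\{g\in[0,\infty)^V:\ \sum_xg_x=B\Bigr\}.
\]
By Proposition \ref{concave}, $M$ is concave on $S$, so every local maximum is global. For the discrete problem in which $k$ spins are to be pinned, Bresler, Koehler and Moitra \cite{BKM} used \eqref{ghs} to prove submodularity, and Chen and Mossel \cite{CM} studied the computational complexity.

\begin{Proposition}[Symmetric maximizers]
Let $\Gamma$ be a group of permutations of $V$ that preserves $J$, $h$ and $w$. Then $M$ has a $\Gamma$-invariant maximizer. If $\Gamma$ acts transitively, the uniform field $g\equiv B/|V|$ is optimal.
\end{Proposition}

\begin{proof}
The images of a maximizer under $\Gamma$ are maximizers. By concavity so is their average, which is $\Gamma$-invariant.
\end{proof}

Without symmetry, a near maximizer is found by projected stochastic gradient ascent. Let $n=|V|$, fix an integer $T\ge1$, and put $\eta:=B/\sqrt{2nT}$. Start from any $g_1\in S$. Given $g_t$, draw two independent samples $\sigma,\sigma'$ of $\mu_{J,h+g_t}$, set
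\[
\xi_t(x):=\tfrac12\,(\sigma_x-\sigma'_x)\sum_zw_z\,(\sigma_z-\sigma'_z),\qquad x\in V,
\]
and let $g_{t+1}$ be the Euclidean projection of $g_t+\eta\,\xi_t$ onto $S$. Denote $\bar g:=\frac1T\sum_{t=1}^Tg_t$. Once concavity is known the analysis is the standard one, see Zinkevich \cite{Zin}.

\begin{Proposition}[Gradient ascent]\label{ascent}
For every $J\ge0$,
\[
E\,M(\bar g)\ \ge\ \max_SM-2B\sqrt{2n/T}.
\]
\end{Proposition}

\begin{proof}
The conditional mean of $\xi_t$ given $g_t$ is $\chi(J,h+g_t)\,w=\nabla M(g_t)$, and $\|\xi_t\|^2\le4n$. Let $g^*$ be a maximizer. Projection onto $S$ does not increase the distance to $g^*$, so
\[
\|g_{t+1}-g^*\|^2\le\|g_t-g^*\|^2-2\eta\,\xi_t\cdot(g^*-g_t)+4n\eta^2 .
\]
By concavity, $\nabla M(g_t)\cdot(g^*-g_t)\ge M(g^*)-M(g_t)$. Take expectations, sum over $t$ and use $\|g_1-g^*\|^2\le2B^2$ to obtain
\[
M(g^*)-\frac1T\sum_{t=1}^TE\,M(g_t)\le\frac{B^2}{\eta T}+2n\eta=2B\sqrt{2n/T}.
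\]
By concavity again, $M(\bar g)\ge\frac1T\sum_tM(g_t)$.
\end{proof}

\begin{Remark}\rm
An expected error $\varepsilon$ is reached after $T=\lceil8nB^2/\varepsilon^2\rceil$ steps, whatever the couplings. With the ghost spin of \S\ref{s32}, each step needs two samples of a ferromagnet without field. By Jerrum and Sinclair \cite{JS} and Randall and Wilson \cite{RW}, such a sample can be produced within total variation distance $\delta$ in time polynomial in the size of the input and in $1/\delta$. Since $0\le M\le1$, using approximate samples changes $E\,M(\bar g)$ by at most $2T\delta$. The resulting randomized algorithm runs in time polynomial in the size of the input, $B$ and $1/\varepsilon$.
\end{Remark}

\section{Infrared bounds}\label{s5}

In this section we apply \eqref{hmono} and \eqref{dinv} to oscillating test functions. Let $L_J$ be the Laplacian associated to the couplings, defined by
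\[
u\cdot L_Ju:=\sum_{\{x,y\}}J_{xy}\,(u_x-u_y)^2 .
\]
Let $V=(\Z/2\ell\Z)^d$ with $\ell\ge2$, and let $J_{xy}=\beta>0$ for nearest neighbours and $J_{xy}=0$ otherwise. For these couplings the infrared bound of Fr\"ohlich, Simon and Spencer \cite{FSS} states that
\begin{equation}\label{fss}
f\cdot\chi(J,0)f\le f\cdot L_J^{-1}f\qquad\text{whenever }\textstyle\sum_xf_x=0,
\end{equation}
where $L_J$ is inverted on the vectors with zero sum. The proof uses reflection positivity, which is lost when the field is inhomogeneous or the couplings are generic. We treat the two situations in turn.

\begin{Proposition}[Inhomogeneous fields]
For the nearest neighbour model on $(\Z/2\ell\Z)^d$, every $\beta>0$ and every field $h\ge0$,
\[
\Var_{\mu_{J,h}}(\sigma_f)\le f\cdot L_J^{-1}f\qquad\text{whenever }\textstyle\sum_xf_x=0 .
\]
The same bound holds for the model in any subset $\Lambda$ of the torus with plus boundary conditions.
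\end{Proposition}

\begin{proof}
Combine \eqref{fss} with $\chi(J,h)\preceq\chi(J,0)$. For the last assertion let $h_x\to\infty$ for all $x\notin\Lambda$.
\end{proof}

We say that $J$ is \emph{transitive} if the permutations of $V$ that preserve $J$ act transitively on $V$.

\begin{Proposition}[Transitive couplings]\label{irt}
If $J\ge0$ is transitive, then for every field $h\ge0$,
\begin{equation}\label{ir}
\chi(J,h)^{-1}\succeq L_J-(2\log2-1)\,I .
\end{equation}
\end{Proposition}

\begin{proof}
By \eqref{mono} it suffices to consider $h=0$. For $s\in[0,1]$ let $G^s:=\chi(sJ,0)$, so that $G^0=I$. By transitivity,
\[
e(s):=\sum_yJ_{xy}\,(1-G^s_{xy})
\]
does not depend on $x$. The right hand side of \eqref{dinv} equals $(u_x-u_y)^2-(1-G_{xy})(u_x^2+u_y^2)$. Multiplying by $J_{xy}$ and summing over pairs,
\[
\frac{d}{ds}\,(G^s)^{-1}\succeq L_J-e(s)\,I .
\]
To integrate $e$, consider
\[
\psi(s):=\frac1{|V|}\log\sum_\sigma\exp\Bigl\{-s\sum_{\{x,y\}}J_{xy}\,(1-\sigma_x\sigma_y)\Bigr\}.
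\]
Then $\psi'=-e/2$ and $\psi(0)=\log2$. Also $\psi(1)\ge0$, because the configuration $\sigma\equiv1$ contributes $1$ to the sum. Hence $\int_0^1e(s)\,ds\le2\log2$, and $(G^1)^{-1}\succeq I+L_J-(2\log2)\,I$.
\end{proof}

\begin{Remark}\rm
Let $V$ be a discrete torus, let $J$ be translation invariant and let $h$ be constant. The matrices $J$ and $\chi$ are diagonalized by plane waves, with eigenvalues $\hat J(k)$ and $\hat\chi(k)$, and \eqref{ir} reads
\[
\frac1{\hat\chi(k)}\ \ge\ \hat J(0)-\hat J(k)-(2\log2-1).
\]
In particular $\hat\chi(k)\le2/(\hat J(0)-\hat J(k))$ as soon as $\hat J(0)-\hat J(k)\ge0.78$, at any temperature and for couplings of any range. The bound gives no information at momenta where $\hat J(0)-\hat J(k)\le2\log2-1$.

In the same setting \eqref{mono} says that $1/\hat\chi(k)+\hat J(k)$ is nondecreasing in $J$ for each $k$. For the nearest neighbour model on $(\Z/2\ell\Z)^d$ with $h=0$ and $k=(\pi,\dots,\pi)$ we have $\hat J(k)=-2d\beta$. Flipping the spins of one sublattice shows that $\hat\chi(k)$ is the variance per site of the total magnetization of the \emph{anti}ferromagnet. This variance is therefore strictly decreasing in $\beta$, on both sides of the phase transition, and it is at most the Curie--Weiss value $1/(1+2d\beta)$.
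\end{Remark}

\section{Other spin distributions}\label{s6}

Property (C) is linear in $\sigma_z$, and \eqref{infield} is bilinear in $\sigma_x$ and $\sigma_y$. In this section we use this to pass from Ising spins to their positive linear combinations.

\begin{Definition}\rm
An even probability measure $\pi\ne\delta_0$ on $\R$ is in the \emph{Griffiths--Simon class} if there are finite Ising ferromagnets without field and weights $a^{(n)}_i\ge0$ such that the laws $\pi^{(n)}$ of $\sum_ia^{(n)}_i\sigma_i$ converge weakly to $\pi$, and $\sup_n\int e^{bs^2}\pi^{(n)}(ds)<\infty$ for every $b>0$.
\end{Definition}

The class contains the uniform measure on $\{-S,-S+1,\dots,S\}$, by Griffiths \cite{Gr69}, and the measures with density proportional to $e^{-\lambda s^4-as^2/2}$, where $\lambda>0$ and $a\in\R$, by Simon and Griffiths \cite{SG}.

\begin{Proposition}[Real valued spins]\label{gs}
Let $\pi_x$, $x\in V$, be in the Griffiths--Simon class. Both parts of Theorem \ref{t1} hold for the probability measures on $\R^V$ proportional to
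\begin{equation}\label{phi}
\exp\bigl\{\tfrac12\,\varphi\cdot J\varphi+h\cdot\varphi\bigr\}\prod_x\pi_x(d\varphi_x),
\end{equation}
where $h\ge0$ and $J$ is symmetric with nonnegative entries, the diagonal included.
\end{Proposition}

\begin{proof}
Replace each $\pi_x$ by its approximation $\pi_x^{(n)}$. Then \eqref{phi} is the law of the variables $\varphi_x=\sum_ia_{x,i}\,\sigma_{x,i}$ under an Ising ferromagnet with nonnegative field, and $\varphi_f:=\sum_xf_x\varphi_x$ is a linear combination of its spins. Sum property (C) over the sites $(z,i)$ with weights $a_{z,i}$, and sum \eqref{infield} over the pairs of sites $(x,i),(y,j)$ with weights $a_{x,i}\,a_{y,j}$. This gives, for all $x,y,z\in V$,
\begin{equation}\label{both}
\kappa(\varphi_f,\varphi_f,\varphi_z)\le0,\qquad\kappa(\varphi_f,\varphi_f,\varphi_x\varphi_y)\le2\,(\chi f)_x\,(\chi f)_y .
\end{equation}
The uniform bound on $\int e^{bs^2}\pi^{(n)}_x(ds)$ implies that the normalizing constants and all the moments converge as $n\to\infty$. So \eqref{both} holds for \eqref{phi}. The matrix $\chi$ is positive definite, because no $\pi_x$ is a point mass.

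The first inequality in \eqref{both} gives part (a), and also $\partial(\chi^{-1})/\partial h_z\succeq0$. The second one says that $\dot\chi\preceq\chi\,\dot J\,\chi$ for the derivative in any symmetric direction $\dot J\ge0$. This is the same as $(\chi^{-1})^{\textstyle\cdot}+\dot J\succeq0$, and part (b) follows by integration.
\end{proof}

For the translation invariant $\varphi^4$ model on a torus, lowering $a$ amounts to raising the diagonal of $J$. Proposition \ref{gs} then gives $\partial(1/\hat\chi(k))/\partial a\le1$ at every momentum $k$. For $k=0$ and $h=0$ this is the bound that follows from \eqref{leb}, see \cite{GJ}.

\begin{Remark}\rm
Part (a) also holds for the quantum Ising model. Let $\sigma^1_x,\sigma^3_x$ be Pauli matrices, $A=\sum_{\{x,y\}}J_{xy}\sigma^3_x\sigma^3_y+\sum_xh_x\sigma^3_x$ and $D=\sum_x\gamma_x\sigma^1_x$ with $\gamma_x>0$. By the Lie--Trotter formula,
\[
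\frac{\Tr\bigl(\sigma^3_z\,e^{A+D}\bigr)}{\Tr e^{A+D}}=\lim_{N\to\infty}\frac{\Tr\bigl(\sigma^3_z\,(e^{A/N}e^{D/N})^N\bigr)}{\Tr\,(e^{A/N}e^{D/N})^N}.
\]
The ratio on the right is a magnetization of the Ising ferromagnet on $V\times\Z/N\Z$ with couplings $J_{xy}/N$ within layers, couplings $-\frac12\log\tanh(\gamma_x/N)$ between consecutive layers, and fields $h_x/N$. It is concave in $h\in[0,\infty)^V$, and so is its limit.
\end{Remark}

\section{Conclusions}

The GHS and Lebowitz inequalities fix the sign of each entry of two families of matrices. We have seen that these matrices are also negative semidefinite. This makes the magnetization jointly concave in the nonnegative fields and the self-energy monotone at all momenta, for ferromagnets on arbitrary finite graphs. The only correlation inequalities used in the proof of Theorem \ref{t1} are those of Griffiths.

Two questions remain open. The first is whether the constant $2\log2-1$ can be removed from \eqref{ir}. This would give the infrared bound at small momenta for every translation invariant ferromagnet, which our results do not. The second is whether Theorem \ref{t1} holds for all the single spin distributions for which Ellis, Monroe and Newman \cite{EMN} proved the GHS inequality. Lemma \ref{compare} uses that a spin takes only two values, and for real valued spins we reach only the Griffiths--Simon class.

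\end{document}
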